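\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\newcommand{\oo}{\mathfrak o}
\newcommand{\hh}{\mathfrak h}
\newcommand{\nn}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\bF}{\mathbf F}
\newcommand{\bV}{\mathbf V}
\newcommand{\e}{\varepsilon}
\newcommand{\se}{\subseteq}
\newcommand{\sect}[1]{\bigskip\bigskip\noindent{\Large\textbf{#1}}\par\medskip}
\newcommand{\head}[1]{\bigskip\noindent\textbf{#1}\ }
\newcommand{\pf}{\medskip\noindent\textbf{Proof:}\ }
\newcommand{\ep}{\hfill$\blacksquare$\medskip}

\begin{document}

\title[Raghunathan's conjecture in positive characteristic]{Raghunathan's conjecture for $S$-arithmetic lattices in positive characteristic}
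\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that orbits of split unipotent groups on $S$-arithmetic quotients over global function fields have homogeneous closures and are equidistributed in them. There is no restriction on the characteristic.
\end{abstract}

\sect{1. Introduction}

Ratner proved that unipotent flows on finite-volume quotients of real Lie groups are rigid: ergodic measures and orbit closures are homogeneous, and each orbit is equidistributed in its closure \cite{R1}, \cite{R2}. The statement about orbit closures had been conjectured by Raghunathan. Ratner \cite{R3} and Margulis--Tomanov \cite{MT} extended the theory to $S$-arithmetic groups in characteristic zero.

Orbit closures provide the last step in the proofs by Eskin \cite{Es} and Wortman \cite{Wo} that quasi-isometries of non-cocompact higher rank lattices are commensurators. Ratner's theorem was unavailable in positive characteristic, and for that reason the results of \cite{Wo} are weaker over function fields. The one orbit closure needed there was later determined by Einsiedler--Mohammadi \cite{EM}. The case of a general unipotent flow has remained open; see the introductions of \cite{MS} and \cite{ELM}.

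We prove Raghunathan's conjecture, together with the equidistribution theorem, for $S$-arithmetic lattices in every positive characteristic.

\head{Summary of definitions.}
Let $K$ be a global function field of characteristic $p$, let $S$ be a finite nonempty set of places, and let $\mathbf G$ be a linear algebraic $K$-group. Put $G=\prod_{v\in S}\mathbf G(K_v)$. Let $\Gamma<G$ be commensurable with $\mathbf G(\cO_S)$, and assume that it is a lattice. This is automatic if $\mathbf G$ is semisimple.

A \emph{split unipotent subgroup} of $G$ is a product $U=\prod_v\mathbf U_v(K_v)$, where each $\mathbf U_v$ is a split unipotent $K_v$-subgroup of $\mathbf G$. A probability measure on $G/\Gamma$ is \emph{homogeneous} if it is carried by one orbit of its stabilizer. That orbit is then closed.

A \emph{polynomial F\o lner sequence} for $U$ is a sequence of polynomial maps $\varphi_i:\prod_v\oo_v^r\to U$ of bounded degree, with $\varphi_i(0)=1$, such that the images $m_i$ of Haar probability measure satisfy $\|um_i-m_i\|\to0$ for all $u\in U$. Here $\oo_v$ is the valuation ring of $K_v$. Such sequences exist: use coordinates adapted to a central series, and large boxes that are subgroups.

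\head{Orbits of unipotent groups.} The main results are the following.

\head{Theorem 1.1} \emph{Let $H<G$ be generated by the $H$-conjugates of a split unipotent subgroup of $G$. For every $x\in G/\Gamma$ there is a closed subgroup $L$ with $H\le L\le G$ such that $\overline{Hx}=Lx$ and $Lx$ carries an $L$-invariant probability measure.}

\medskip
The theorem applies to split unipotent subgroups themselves. It also applies to $\prod_v\mathbf H_v(K_v)^+$ for reductive $K_v$-subgroups $\mathbf H_v$, and to semidirect products of these two kinds of group.

\head{Theorem 1.2} \emph{Let $U<G$ be a split unipotent subgroup and let $x\in G/\Gamma$. For every polynomial F\o lner sequence, $m_i*\delta_x$ converges to the $U$-ergodic homogeneous measure with support $\overline{Ux}$.}

\medskip
For instance, if $u:K_v\to G$ is a one-parameter unipotent subgroup, then the averages of $\delta_{u(z)x}$ over the balls $|z|\le R$ converge for \emph{every} $x$.

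Both theorems rest on a classification of measures, which we prove along the way in a sharper form (Proposition 4.1).

\head{Theorem 1.3} \emph{Let $U<G$ be a split unipotent subgroup. Every $U$-invariant ergodic probability measure on $G/\Gamma$ is homogeneous. The same holds if $\Gamma$ is any discrete subgroup of $G$ whose finite $p$-subgroups have bounded order.}

\medskip
The second assertion covers all cocompact lattices in semisimple groups. We do not prove Theorems 1.1 and 1.2 for non-arithmetic lattices.

\head{Bibliographic note.}
In positive characteristic, Mohammadi treated horospherical subgroups \cite{Mo}. Einsiedler--Ghosh classified measures invariant under semisimple groups when $p$ is large \cite{EG}. Einsiedler--Mohammadi classified joinings of maximal horospherical actions, and orbit closures for the diagonal of $G\times G$ \cite{EM}. Mohammadi--Salehi Golsefidy classified, for all $p$, the $U$-ergodic measures that are also invariant under a diagonalizable group expanding $U$, and deduced the classification of measures for semisimple groups \cite{MS}.

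\head{Comparison with characteristic zero.}
We use Ratner's idea that the drift between two nearby orbits produces new invariance, in a form close to that of \cite{MT}. In characteristic zero the drift enlarges the stabilizer only finitely often. In characteristic $p$ it may add a group defined over $k^p$, then one over $k^{p^2}$, and so on. The lack of a bound on this process is the obstacle identified in \cite{EM}.

We deal with it by letting polynomial \emph{curves} in the stabilizer drift, rather than points. Curves of a fixed degree form an algebraic group, whatever the stabilizer may be. A counting argument then shows that the degree can be bounded.

Several other ingredients are borrowed. Lemma 4.2 is the linearization method of Dani--Margulis \cite{DM}. Lemma 5.1 is related to the structure theory in \cite{MS}, and Lemma 5.4 to the use of epimorphic subgroups in \cite{Moz}. Proposition 7.4 is a version of the entropy argument of \cite{MT}, and its conclusion is close to the main theorem of \cite{MS}.

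\sect{2. Definitions}

\head{Restriction of scalars.}
Choose $T\in K$ whose set of poles is $S$. Put $\varpi=T^{-1}$, $\cO=\mathbb F_p[T]$, $k=\mathbb F_p((\varpi))$ and $\oo=\mathbb F_p[[\varpi]]$, with $|\varpi|=1/p$. Logarithms are to base $p$. Restriction of scalars makes $G$ a closed subgroup of some $\GL_n(k)$, with a finite index subgroup of $\Gamma$ inside $\GL_n(\cO)$.

The three theorems descend from finite covers. We therefore assume $\Gamma<\GL_n(\cO)$, and regard $G/\Gamma$ as a closed subset of $\GL_n(k)/\Gamma$. Since $\Gamma$ is a lattice in $G$, the map $G/\Gamma\to\GL_n(k)/\GL_n(\cO)$ is proper \cite[1.13]{Rag}. From now on $K=\mathbb F_p(T)$. The stabilizer of a point $x$ is written $\Gamma_x$.

A \emph{polynomial group} is a unipotent subgroup of $\GL_n(k)$ generated by the image of a polynomial map $c:k^r\to\GL_n(k)$ with $c(0)=1$. Split unipotent subgroups are examples.

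\head{Subfields.}
The letter $q$ always denotes a power of $p$, and $k^q$ is the field of $q$-th powers. A set of matrices is \emph{$q$-closed} if it is Zariski closed when $k$ is viewed as a vector space over $k^q$. This property persists when $q$ increases. A $q$-closed subgroup $H$ of $\GL_n(k)$ is the group of $k^q$-points of its Zariski closure $\mathbf H$ in $\Res_{k/k^q}\GL_n$, and $\mathbf H$ is smooth.

\head{Weights.}
Let $\mathfrak q$ be an algebra of block upper triangular, or of block diagonal, matrices. Let $Q=M\ltimes R$ be its group of units, with $M$ block diagonal and $R$ unipotent. A nontrivial diagonal cocharacter $\lambda$ gives each matrix entry a weight. Let $J$ be the largest weight.

We write $W^+$, $Z$ and $W^-$ for the subgroups of $Q$ of positive, zero and negative weight, and put
$$P=ZW^+,\qquad P^-=W^-Z,\qquad \Omega=W^-ZW^+.$$
The $Z$-component of an element of $\Omega$ is its \emph{Levi part}. The element $a=\lambda(\varpi^{-1})$ expands $W^+$. Put
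$$O=\{\,g\in Q\mid g\equiv1 \bmod \varpi\,\},\qquad A_t=a^tOa^{-t}.$$

\head{Limits of measures.}
We often use the following consequence of ergodicity. Suppose that $\mu$ is $U$-ergodic, that $\nu_j\le C\nu_j'$ are probability measures, and that $\nu_j'\to\mu$. If all limits of $\nu_j$ are $U$-invariant, then $\nu_j\to\mu$. We call this \emph{domination}.

\head{Polynomials on balls.}
We need two estimates from \cite{KT} and \cite{Gh}, which go back to \cite{KM}. The constants $C,\alpha>0$ depend only on the degree, the dimensions and the field.

First, if $f$ is a vector-valued polynomial on a ball $B$, then $\|f\|\le\e\sup_B\|f\|$ on a proportion at most $C\e^\alpha$ of $B$. In particular, the supremum on the next larger ball is bounded by a constant times $\sup_B\|f\|$.

Second, let $\varphi:B\to\GL_n(k)$ be polynomial and let $0<\rho\le1$. Suppose that $\sup_B\|\varphi(z)w\|\ge\rho$ for every nonzero decomposable $w\in\bigwedge^l\cO^n$ and every $l$. Then $\varphi(z)\cO^n$ contains a nonzero vector of norm less than $\e\rho$ for a proportion at most $C\e^\alpha$ of the points $z\in B$. We call this \emph{nondivergence}.

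\sect{3. Outline}

Section 4 deduces Theorems 1.1 and 1.2 from Proposition 4.1. It is logically the last step, but it is the least technical, so it comes first. The rest of the paper proves Proposition 4.1 for a $U$-ergodic measure $\mu$ with stabilizer $L$.

Section 5 contains the algebra. In particular it selects a cocharacter $\lambda$ for which no vector fixed by the leading terms of $U$ has negative weight.

In Section 6 we show that a small displacement between generic points approximately preserves the polynomial curves in $L\cap W^+$.

In Section 7 we assume that the measures $a^{-t}\mu$ do not escape to the cusp. The size of $L\cap W^+$ then bounds from below the dimension of $\mu$ in the direction of $W^-$. The curves of one fixed degree bound the same dimension from above. Hence curves of higher degree contribute nothing new. It follows that $L$ contains a conjugate of a power of $\lambda$, and then that $\mu$ is homogeneous.

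Section 8 removes the assumption about the cusp.

\sect{4. Orbit closures}

We assume the following result, whose proof ends in Section 8.

\head{Proposition 4.1} \emph{Let $\Gamma$ be any subgroup of $\GL_n(\cO)$, let $U$ be a polynomial group, and let $\mu$ be a $U$-invariant ergodic probability measure on $\GL_n(k)/\Gamma$, with stabilizer $L$. Then $\mu$ is homogeneous. Moreover, there are an open subgroup $L_1\le L$ containing $U$ and a number $q$ such that $gUg^{-1}\le L$ for every $g$ in the $q$-closure of $L_1$.}

\medskip
After conjugating, the point in Theorems 1.1 and 1.2 is $x_0=\Gamma$. Let $\nu$ be a limit of the measures $m_i*\delta_{x_0}$. It is $U$-invariant, and it is a probability measure by nondivergence and Mahler's criterion.

\head{Rational vectors.}
Let $W$ be a representation of $\Res_{K/K^q}\GL_n$ defined over $K^q$. Then $\GL_n(k)$ acts on $W(k^q)$, and $\GL_n(\cO)$ preserves an $\mathbb F_p[T^q]$-lattice $\Delta\se W(K^q)$. We call the elements of $W(K^q)$ \emph{rational vectors of level $q$}. Up to isomorphism there are countably many of them.

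\head{Lemma 4.2} \emph{For $\nu$-almost every $g\Gamma$, each $U$-fixed vector in $gW(K^q)$ lies in $W(K^q)$.}

\pf Let $E\se W(k^q)$ be the space of $U$-fixed vectors, and let $\rho(g\Gamma)$ be the rank of $g\Delta\cap E$. If $g\Gamma\in\overline{Ux_0}$, then $\Delta\cap E\se g\Delta$. So it suffices to show that $\rho\le\rho(x_0)$ almost everywhere.

Let $l$ be the largest value that $\rho$ takes with positive probability, and suppose $l>\rho(x_0)$. Let $\cD$ be the set of primitive decomposable vectors in $\bigwedge^l\Delta$, taken modulo $\mathbb F_p^*$, and let $E'=\bigwedge^lE$. Then $\cD\cap E'$ is empty. Choose a number $b$ and a compact set $Y$ with $\nu(Y)>0$ such that, for $g\Gamma\in Y$, the set $g\cD\cap E'$ consists of one vector, of norm at most $b$.

Fix $0<\e<1$ and put
$$f(v)=\max\{\,\e\|v\|/b,\ d(v,E')/\eta\,\}.$$
If $\eta$ is small, then $f>1$ on $\cD$. By discreteness and compactness we may also arrange that $Y$ has a neighborhood $Y'$ with the following property: for $g\Gamma\in Y'$, exactly one $v\in g\cD$ has $f(v)\le1$, and that vector has $f(v)\le\e$.

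Suppose $\varphi_i(z)x_0\in Y'$, and let $\varphi_i(z)w$ be the distinguished vector. Let $B_z$ be the largest ball around $z$ on which $f(\varphi_iw)\le1$. It is a proper sub-ball of the domain, since $\varphi_i(0)=1$. If $B_{z'}\se B_z$, uniqueness at $z'$ shows that both balls belong to the same $w$, so they are equal. Thus distinct balls are disjoint.

At each point of $B_z$ that is mapped into $Y'$ we have $f(\varphi_iw)\le\e$. By maximality of $B_z$, such points form a proportion $O(\e^\alpha)$ of $B_z$. Hence $\nu(Y)=O(\e^\alpha)$ for all $\e$, a contradiction. \ep

\head{Normal closures.}
Let $G_q(U)<\GL_n(k)$ be the pointwise stabilizer of all $U$-fixed rational vectors of level $q$. Finitely many vectors suffice to define it, and their $\Gamma$-orbits are discrete. Thus $G_q(U)x_0$ is closed and homeomorphic to $G_q(U)/\Gamma_q$, where $\Gamma_q=\Gamma\cap G_q(U)$. Let $N_q$ be the normal closure of $U$ in $G_q(U)$.

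\head{Proposition 4.3} \emph{The measure $\nu$ is $U$-ergodic and homogeneous, its support is $\overline{Ux_0}$, and it is $N_q$-invariant for some $q$.}

\pf Let $x=g\Gamma$ be a $\nu$-typical point, so that Lemma 4.2 holds at $x$ for all $W$ and all levels. Let $\mu$ be the ergodic component at $x$, with $L$, $L_1$ and $q$ as in Proposition 4.1. By ergodicity, $\supp\mu=L_1x$.

Put $\Lambda=\Gamma\cap g^{-1}L_1g$. By Chevalley's theorem, the $q$-closure of $\Lambda$ is the stabilizer of a rational line. The group $\Lambda$ acts on this line through $\mathbb F_p^*$. Taking a tensor power, we find a rational vector $w$ whose stabilizer is the $q$-closure of $\Lambda$.

The map $\ell x\mapsto\ell gw$, for $\ell\in L_1$, sends $\mu$ to a $U$-invariant probability measure on a vector space. A nonconstant polynomial spends almost no time in a compact set, so this measure is carried by $U$-fixed vectors. By continuity $gw$ is $U$-fixed, and by Lemma 4.2 it is rational. Hence $G_q(U)$ fixes $gw$, and so lies in the $q$-closure of $L_1$. Proposition 4.1 now gives $N_q\le L$.

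The closures of the $N_q$-orbits in $G_q(U)/\Gamma_q$ are the left cosets of the group $\overline{N_q\Gamma_q}$. They therefore form a partition. We have
$$\overline{N_qx}\se\supp\mu\se\overline{Ux_0}\se\overline{N_qx_0},$$
so these four sets are equal.

It remains to see that at most one $U$-ergodic homogeneous measure has a given support $Y$. By Baire's theorem, the stabilizer of such a measure is open in the stabilizer of $Y$. So two such measures are invariant under a common open subgroup containing $U$. That subgroup is transitive on $Y$ by ergodicity, and the measures coincide. Thus almost all ergodic components of $\nu$ are equal. \ep

The uniqueness just proved shows that $\nu$ does not depend on the subsequence. This proves Theorem 1.2.

\head{Proof of Theorem 1.1.}
Let $H$ be generated by the conjugates of $U$. An open subgroup of $\overline H$ contains an open subgroup of each of these conjugates. It therefore has the same $q$-closure as $H$, for every $q$.

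Let $w$ be a rational vector not fixed by $H$. The set of $h\in\overline H$ for which $hUh^{-1}$ fixes $w$ is a proper, relatively $q$-closed subset, so it is nowhere dense. By Baire's theorem there is an $h\in\overline H$ such that $U'=hUh^{-1}$ fixes the same rational vectors as $H$.

Then $\overline H\le G_q(U')$ for every $q$, so the normal closure of $U'$ in $G_q(U')$ contains $H$. By Proposition 4.3, $\overline{U'x_0}$ is the support of an $H$-invariant homogeneous measure. It equals $\overline{Hx_0}$, because $U'\le\overline H$. The stabilizer of this measure lies in $G$, since it preserves a subset of $G/\Gamma$. \ep

\sect{5. Graded subgroups}

Let $\nn=\bigoplus_{i\ge1}\nn_i$ be a finite-dimensional graded associative $k$-algebra with a fixed homogeneous basis. A scalar $b\in k$ acts on the group $1+\nn$ by multiplying $\nn_i$ by $b^i$. We call a subgroup \emph{graded} if, for some $N\ge1$, it is invariant under $b^N$ for all $b\in k$. The groups $W^\pm$ are of the form $1+\nn$, with the action given by $\lambda^{\pm1}$.

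\head{Lemma 5.1} \emph{Let $H\le1+\nn$ be graded. There are a number $q$, depending only on $\nn$ and $N$, and a graded $k^q$-subspace $\mathfrak s\se\nn$ such that multiplication $(1+\mathfrak s)\times H\to1+\nn$ is a homeomorphism. Let $\sigma(\gamma)$ be the first component of $\gamma$, and let $\Psi(\gamma)$ be the vector of $q$-th powers of the coordinates of $\sigma(\gamma)-1$. Then $\Psi$ is a polynomial map over $k^q$.}

\pf Multiplying the grading by $N$, we may assume $N=1$.

We first recall that if $p\nmid m$, then $y=\sum\pm f_j(y)^m$ for some $f_j\in k[y]$. Indeed, the additive group generated by the polynomials $(\alpha y+\beta)^m$ is stable under the operators $y^l\mapsto\alpha^l\beta^{m-l}y^l$. For each $l\ne1$, the choice $\alpha=\varpi^{l-m}$, $\beta=\varpi^l$ gives an operator that fixes $y^l$ and moves $y$. Subtract the identity from each of these operators and apply their product to $(y+1)^m$. The result is a nonzero multiple of $y$, and we rescale $y$.

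Write $i=p^\nu m$ with $p\nmid m$. Suppose $h\in H$ has leading term $Y\in\nn_i$. Then $y\mapsto\prod_j(f_j(y)\cdot h)^{\pm1}$ is a polynomial map $k\to H$ with leading term $y^{p^\nu}Y$. So the leading terms of degree $i$ form a $k^{p^\nu}$-subspace of $\nn_i$. Choose a complement $\mathfrak s_i$ and a basis, and let $s_1,\dots,s_l$ be the resulting polynomial maps for all $i$, ordered by degree.

Solving degree by degree, we can write each $\gamma$ uniquely as $\sigma\,s_1(y_1)\cdots s_l(y_l)$ with $\sigma\in1+\bigoplus\mathfrak s_i$. Moreover $\gamma\in H$ exactly when $\sigma=1$. The solution uses a bounded number of ring operations and of the continuous maps $x\mapsto x_j$ defined by $x=\sum_{j<p}\varpi^jx_j^p$.

A function of $x$ built in this way is a polynomial in the components $x_j$ of $x=\sum_{j<q}\varpi^jx_j^q$, for a bounded $q$. Its $q$-th power is then a polynomial over $k^q$ in the $k^q$-linear coordinates $x_j^q$. \ep

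Thus a graded subgroup is $q$-closed, and its Zariski closure is smooth and connected. Let $\chi(H)$ be $1/q$ times the sum of the degrees on its Lie algebra. Then $\varpi^{-q}$ multiplies Haar measure on $H$ by $p^{q\chi(H)}$. We record three consequences.

\begin{quote}
(a) If $H\le H'$ are graded and $\chi(H)=\chi(H')$, then $H=H'$.

(b) A bounded orbit of a graded subgroup in $(1+\nn)/H$ is a point. Indeed, $b\mapsto\Psi((b\cdot u)\gamma)$ is a polynomial on $k^q$.

(c) If $\nn'\se\nn$ is a graded subalgebra and $H'=H\cap(1+\nn')$, then $(1+\nn')/H'\to(1+\nn)/H$ is proper. Indeed, this map is a continuous injection that commutes with a contraction of both spaces.
\end{quote}

Comparing dimensions shows that a conjugate of $H$ contained in $H$ equals $H$. In particular, normalizers of graded subgroups are $q$-closed.

\head{Lemma 5.2} \emph{Let $L\le Q$ be a closed subgroup containing $\lambda(b^N)$ for all $b\in k^*$. Then all elements of $L$ near $1$ lie in $(L\cap W^-)(L\cap P)$.}

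\pf The group $L\cap W^-$ is graded. So $W^-=(L\cap W^-)\Sigma$, where $\Sigma=(1+\mathfrak s)^{-1}$. If the lemma fails, there are elements $\sigma_j\ell_j\in L$ with $1\ne\sigma_j\in\Sigma$ and $\ell_j\in P$, both tending to $1$. Conjugate by suitable negative powers of $a^{Nq}$, so that $\sigma_j$ stays in a compact subset of $\Sigma-\{1\}$. We still have $\ell_j\to1$. A limit lies in $L\cap\Sigma-\{1\}$, which is empty. \ep

\head{Choosing the cocharacter.}
Suppose that $U\le W^+$ is generated by the values of a family of polynomial curves $c:k\to W^+$ with $c(0)=1$, whose entries of weight $w$ have degree at most $w$. The \emph{top part} of such a curve is
$$c_0(z)=\lim_{\tau\to0}\lambda(\tau)c(z/\tau)\lambda(\tau)^{-1}.$$
Let $U_0$ be the group generated by the values of the top parts. It is normalized by $\lambda$, and it does not change when $U$ is conjugated by $W^+$.

We call $U$ \emph{adapted} to $\lambda$ if, in every rational representation of $M$ over $\overline k$, no $\lambda$-eigenvector of negative weight is fixed by the image of $U_0$.

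The same condition then holds for representations of $\Res_{k/k^q}Q$, since over $\overline k$ this group is an extension of $M$ by a unipotent group. Taking top exterior powers gives:
\begin{quote}
$(*)$ On a $k^q$-subspace of $\mathfrak q$ invariant under $U_0$ and $\lambda(k^q-\{0\})$, the sum of the weights is nonnegative.
\end{quote}

\head{Lemma 5.3} \emph{Let $U<M$ be a nontrivial polynomial group. After a finite purely inseparable extension of $k$ and a conjugation, $U$ is adapted to a cocharacter that has determinant $1$ on each block.}

\pf Let $c$ generate $U$. Consider cocharacters of $M$ over the perfect closure of $k$, with rational weights. Call one \emph{admissible} if, for all $i\ge1$, the coefficients of $c$ of degree $i$ involve only weights at least $i$. Admissible cocharacters exist because $U$ is triangularizable. In each split maximal torus they form one of finitely many rational polyhedra. Hence there is an admissible $\lambda$ of least Euclidean norm. Its weights sum to zero on each block.

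Let $c_0$ be obtained by keeping, in each degree $i$, the part of weight $i$. Suppose that the values of $c_0$ fix an eigenvector $w$ of negative weight. We may assume that the representation is irreducible and that $w$ is defined over the perfect closure.

Since $w$ is unstable, Kempf's theorem \cite{Ke} gives a parabolic subgroup, defined over the perfect closure, that contains the stabilizer of the line through $w$. Each of its maximal tori contains a cocharacter $\xi$ that defines the parabolic and is a positive multiple of the point nearest $0$ in the convex hull of the weights of $w$. Take a split maximal torus containing $\lambda$. Then $\langle\xi,\lambda\rangle<0$.

The coefficients of $c_0$ have nonnegative $\xi$-weights, so $\lambda+\e\xi$ is admissible for small $\e>0$. It has smaller norm than $\lambda$, a contradiction.

Finally, extend $k$ to $k^{1/q}$ so that $\lambda$ is defined. Choose a multiple $m$ of $q$ for which $m\lambda$ is integral. The curves $z\mapsto c(z^mx)$, for $x\in k^r$, show that $U$ is adapted to $m\lambda$. \ep

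\head{The opposite group.}
For a graded $V\le W^+$ and a closed subgroup $D\le Z$, put
$$F(V,D)=\{\,h\in W^-\mid Vh\cap\Omega\se W^-DV\,\}.$$

\head{Lemma 5.4} \emph{Suppose that $U$ is adapted to $\lambda$ and that $U_0\le V$. Then $F=F(V,D)$ is a graded subgroup and $\chi(F)\le\chi(V)$. If equality holds, there is an $N$ such that $\lambda(b^N)\in D$ for all $b\in k^*$.}

\pf Let $Y$ be the closure of $W^-DV$ in $Q$. The set $Vh\cap\Omega$ is dense in $Vh$, and $Y\cap\Omega=W^-DV$. So $h\in F$ if and only if $Yh\se Y$. Elements of $W^-$ have finite order, so $F$ is a group, and it is graded.

Take $q$ large, and let $\bF$ be the smooth connected $k^q$-group generated by the Zariski closures of $V$ and $F$. It is normalized by $\lambda$. Its subgroups $\bF^+$, $\bF^0$, $\bF^-$ of positive, zero and negative weight are smooth and connected, and their product is open \cite[2.1.8]{CGP}.

The group $\bF$ preserves the Zariski closure of $P^-V$ under right multiplication, so $\bF^+=\bV$. Applying $(*)$ to $\Lie\bF$ gives
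$$\chi(F)\le\chi(\bF^-(k^q))\le\chi(V).$$
Suppose that equality holds. Then $F=\bF^-(k^q)$, and $\lambda$ has weight zero on $\det\Lie\bF$.

We claim that $\lambda$ takes values in $\bF$. Work over $\overline k$ in $\mathbf Q=\Res_{k/k^q}Q$. Let $\mathfrak m$ be the maximal ideal of the identity in $\overline k[\mathbf Q]$, and let $I$ be the annihilator of the ideal of $\bF$ in $(\overline k[\mathbf Q]/\mathfrak m^l)^*$. For large $l$, the stabilizer of $I$ under conjugation is the normalizer of $\bF$.

Since $\bF$ is smooth, the weight of $\lambda$ on $\det I$ is a multiple of its weight on $\det\Lie\bF$, so it is zero. Also $\bF$ acts trivially on $\det I$, as it is generated by unipotent groups. Hence the stabilizer $\mathbf H$ of a nonzero vector in $\det I$ contains $\lambda$ and $\bF$, and normalizes $\bF$.

If $\lambda$ were nontrivial in $\mathbf H/\bF$, some representation of $\mathbf H/\bF$ would have a vector of negative weight. Every finite-dimensional representation of the stabilizer of a vector embeds in a representation of the ambient group \cite{BHM}. This would contradict adaptedness, and the claim follows.

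The big cell is open and dense, so $\bF(k^q)$ is generated by $V$, $F$ and $\bF^0(k^q)$. Thus $\langle V,F\rangle$ is normal in $\bF(k^q)$. For nonzero $b\in k^q$, the element $\lambda(b)$ is central modulo $\langle V,F\rangle$.

Let $\mathcal S$ be the relative Weyl group of $\bF$ for a maximal split torus containing $\lambda$. It is the Weyl group of the relative root system of the maximal pseudo-reductive quotient \cite[C.2.15]{CGP}. So the cocharacter $\sum_{w\in\mathcal S}w\lambda$ is central in the geometric reductive quotient. That quotient is semisimple, so the sum is zero. Therefore $\lambda(b)^{|\mathcal S|}\in\langle V,F\rangle$. This element lies in $Y\cap Z=D$. \ep

\sect{6. Drift of polynomial curves}

In this section $\Gamma<Q$ is any discrete subgroup. The group $U\le W^+$ is generated by polynomial curves of bounded degree through $1$. We let $\mu$ be a $U$-invariant ergodic probability measure on $Q/\Gamma$, with stabilizer $L\le Q$.

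\head{Groups of curves.}
Let $\cG^d$ be the group of polynomial maps $c:k^2\to W^+$ with $c(0)=1$ whose entries of weight $w$ have degree at most $dw$. We still call these maps curves. The second variable is needed only in Lemma 7.2. Put
$$\cV^d=\{\,c\in\cG^d\mid c(k^2)\se L\,\},\qquad V^d=\{\,c(1,0)\mid c\in\cV^d\,\}.$$
The group $V^d$ contains every value of every $c\in\cV^d$. We consider only those $d$ for which $U\le V^d$, and we omit $d$ when it is fixed.

The group $\cG$ has the form $1+\nn$, graded by degree in $z$. The subgroup $\cV$ is invariant under the dilations $z\mapsto bz$. Let $\sigma$ and $\Psi$ be as in Lemma 5.1 for $\cV\le\cG$.

Put $e=2Jd+1$ and $\theta(c)(z)=a^ec(\varpi^{2J}z)a^{-e}$. This multiplies a coefficient of weight $w$ and degree $i$ by $\varpi^{2Ji-ew}$, so it expands $\cG$. Let
$$\cG[s]=\theta^s(\cG(\oo)),\qquad \cV[s]=\cV\cap\cG[s].$$

\head{Generic points.}
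We average over the following countably many increasing sequences of compact groups, indexed by $s$:
$$\{\,c(z)\mid c\in\cV^d[s]\,\}\quad (z\in K^2-\{0\}),\qquad\qquad \overline{V^d}\cap A_s.$$
By the reverse martingale theorem, almost every point is \emph{generic}, meaning that all these averages tend to $\mu$. Let $\cK$ be a compact set on which each sequence of averages converges uniformly. Its measure can be taken as close to $1$ as we wish.

Call $g$ a \emph{displacement} if $g\cK\cap\cK\ne\emptyset$. A \emph{displacement sequence} is a sequence of displacements tending to $1$. Note that all elements of $L$ near $1$ are displacements.

\head{Lemma 6.1} \emph{Let $\iota:\mathcal A\to Q$ be a continuous retraction of Polish groups. Let $\cH\le\mathcal A$ be closed and an increasing union of compact open subgroups $\cH_s$, with $[\cH_{s+1}:\cH_s]$ bounded. Assume that the groups $\iota(\cH_s)$ form a subsequence of one of the averaging sequences.}

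\emph{Let $g_j$ be a displacement sequence, let $s_j\to\infty$, and let $S_j$ be a right coset of $\cH_{s_j-m}$ in $\cH_{s_j}$, with $m$ fixed. Suppose that}
$$vg_j=\ell_j(v)\,v'\quad\text{\emph{with }}v'\in\cH_{s_j},\quad\text{\emph{for all }}v\in S_j.$$
\emph{Suppose that the sets $\ell_j(S_j)$ approach a compact set $\Sigma$ uniformly, and that the laws of $\ell_j(v)$ tend to $\rho$. Finally, suppose that each $\ell\in\Sigma$ with $\cH\ell\se\Sigma\cH$ normalizes $\cH$. Then $\iota(\supp\rho)\se L$.}

\pf Choose $x_j\in\cK$ with $y_j=g_jx_j\in\cK$. Pass to a limit of the joint laws of $(\ell_j(v),\iota(v)y_j)$. The second marginal is $\mu$, by domination.

For fixed $u\in\cH$ and large $j$, the variables $uv$ and $v$ have the same law, and $\ell_j(uv)\cH=u\ell_j(v)\cH$. Hence the limit law on $\mathcal A/\cH\times Q/\Gamma$ is $\cH$-invariant. It follows that each $\ell\in\supp\rho$ normalizes $\cH$, and so $\cH$ fixes $\ell\cH$. By ergodicity, the conditional law of the second coordinate given $\ell\cH$ is $\mu$.

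Choose $m'$ with $\Sigma^{-1}\Sigma\cap\cH\se\cH_{m'}$, and let $u$ be uniform in $\cH_{m'}$ and independent of $v$. The law of $\iota(uv')x_j=\iota(u\ell_j(v)^{-1})\iota(v)y_j$ tends to
$$\nu=\int\iota(\ell)^{-1}\mu\,d\rho(\ell).$$
If $v_1'v_2'^{-1}\in\cH_{m'}$, then
$$v_1v_2^{-1}=\ell_j(v_1)\,v_1'v_2'^{-1}\,\ell_j(v_2)^{-1}$$
lies in a fixed compact subgroup of $\cH$. So the law of $uv'$ is at most a constant times Haar measure on $\cH_{s_j}$. Each $\iota(\ell)^{-1}\mu$ is $U$-invariant, so domination gives $\nu=\mu$. Since $\mu$ is extremal, $\iota(\ell)\in L$ for $\rho$-almost every $\ell$, and hence for all $\ell\in\supp\rho$. \ep

\head{Moving a curve past a displacement.}
Let $\mathcal P$ be the group of $Q$-valued formal power series in $z$ whose entries of weight $w>0$ vanish to order greater than $dw$. A $Q$-valued power series $\gamma$ with $\gamma(0)\in P^-$ factors uniquely as an element of $\mathcal P$ times an element of $\cG$. This follows from block Gaussian elimination and induction on the weight. The only division needed is by the Levi part of $\gamma(0)$.

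For $g=g^-g^+\in P^-W^+$ and $c\in\cG$, we can therefore write
\begin{equation}\tag{6.1}
cg=\pi g^+\omega_g(c),\qquad\pi\in\mathcal P,\quad\omega_g(c)\in\cG.
\end{equation}
The map $\omega_g$ is polynomial of bounded degree and commutes with dilations. The maps $\omega_h$ with $h\in P^-$ form a right action of $P^-$. If $g\in P$, then $\omega_g(c)=g^{-1}cg$.

Suppose that $g$ is near $1$, that $a^{-es}ga^{es}\in\GL_n(\oo)$, and that $c\in\cG[s]$. Carrying out the factorization over $\oo$ shows that $\omega_g(c)\in\cG[s]$ and that $\theta^{-s}(\pi)$ is integral. The exponent $2Ji-ew$ is positive for every coefficient allowed in $\mathcal P$, except when $w=i=0$. Thus $\pi g^+\to1$ as $g\to1$ and $s\to\infty$, uniformly in $c$ and on bounded sets of $z$.

\head{Proposition 6.2} \emph{Let $g_j$ be a displacement sequence, and suppose that $a^{-es_j}g_ja^{es_j}\in\GL_n(\oo)$ with $s_j\ge0$. Then $\Psi(\omega_{g_j}(c))\to0$ uniformly for $c\in\cV[s_j]$.}

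\pf Suppose not. Along a subsequence, replace $s_j$ by the least $s\ge0$ for which $\|\Psi\circ\omega_{g_j}\|$ exceeds a fixed $\e>0$ somewhere on $\cV[s]$. Since $g_j\to1$, we have $s_j\to\infty$.

A fixed dilation maps $\cV[s]$ into $\cV[s-1]$, and it acts on $\cG/\cV$ as a homeomorphism. By minimality, the curves $\sigma(\omega_{g_j}(c))$ for $c\in\cV[s_j]$ stay in a compact set $\Sigma\se\cG$. Let $\rho$ be a limit of their laws.

Fix $z\in K^2-\{0\}$. We apply Lemma 6.1 to the group $\mathcal A$ of $Q$-valued power series converging on a closed polydisc that contains $z$. The map $\iota$ is evaluation at $z$, and
$$S_j=\cV[s_j],\qquad \ell_j(c)=\pi g_j^+\sigma(\omega_{g_j}(c)).$$
The last hypothesis of the lemma holds by (b) of Section 5. We conclude that each curve in $\supp\rho$ has its value at $z$ in $L$. Such points $z$ are dense, so $\supp\rho\se\cV$. That is, $\Psi\circ\omega_{g_j}\to0$ in probability on $\cV[s_j]$.

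Now let $c_j^*\in\cV[s_j]$ be arbitrary. For $c\in\cV[s_j]$, the function
$$b\mapsto\Psi\big(\omega_{g_j}(c_j^*(z)c(bz))\big)$$
is a polynomial on $k^q$ of degree at most some fixed $D$. Choose $D+1$ distinct units $b\in k^q$. For each of them, $c_j^*(z)c(bz)$ is uniform in $\cV[s_j]$ when $c$ is uniform. So $c$ can be chosen to make all $D+1$ values tend to $0$. By interpolation, the value at $b=0$ also tends to $0$. This contradicts the choice of $s_j$. \ep

\head{Corollary 6.3} \emph{(i) If $\ell\in P$ normalizes $\cV$, and both $x$ and $\ell x$ are generic, then $\ell\in L$.}

\emph{(ii) Every displacement in $P$ that is close enough to $1$ lies in $L$.}

\pf (i) The groups $\ell\cV[s]\ell^{-1}$ have bounded index in $\cV[s+m]$ for a fixed $m$, because the elements $a^{-t}\ell a^t$ are bounded for $t\ge0$. Their averages at $\ell x$ tend to $\ell\mu$. They also tend to $\mu$, by domination.

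(ii) For $g\in P$ near $1$, the integrality condition in Proposition 6.2 holds for all $s$. So if $g$ is a small displacement in $P$, then $g^{-1}\cV g$ has bounded image in $\cG/\cV$. This image is invariant under dilations, so it is trivial. Now apply (i). \ep

\head{The critical scale.}
The curves used above are too short to see a nontrivial Levi part. We can go further once $L$ is known to have a largest subgroup $V^d$ and that subgroup is graded.

\head{Proposition 6.4} \emph{Suppose that $V=V^d$ for all large $d$, and that $V$ is normalized by $\lambda(b^N)$ for all $b\in k^*$. Let $D$ be the closure of the image of $L\cap P$ in $Z$. Suppose that $a^{-t_j}g_ja^{t_j}\to h$, where $g_j$ is a displacement sequence and $t_j\to\infty$ through multiples of $N$. Then $h\in F(V,D)$.}

\pf Since $g_j\to1$, we have $h\in W^-$. In this proof $\sigma$ and $\Psi$ refer to $V\le W^+$. For a multiple $\tau$ of $N$ with $0\le\tau\le t_j$, put $h_{j,\tau}=a^{-\tau}g_ja^\tau$. For $v\in V$, let $w$ be the $W^+$-component of $vh_{j,\tau}$. Then
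$$\Psi(a^\tau wa^{-\tau})=R_{j,\tau}(v)/\Delta(vh_{j,\tau}),$$
where $\Delta$ is a fixed power of the product of the minors defining $\Omega$, and $R_{j,\tau}$ lies in a fixed finite-dimensional space of polynomial maps on $\bV$. We have
$$R_{j,\tau+N}(v)=R_{j,\tau}(a^Nva^{-N}),$$
and $R_{j,\tau}\to0$ for each fixed $\tau$.

Pass to a subsequence. If $R_{j,t_j}$ is bounded, put $\tau_j=t_j$ and $h'=h$. If $\|R_{j,t_j}\|\to\infty$, let $\tau_j$ be least with $\|R_{j,\tau_j}\|>1$, and put $h'=1$. In this second case $t_j-\tau_j\to\infty$. In both cases $\tau_j\to\infty$ and $h_{j,\tau_j}\to h'$, and we may assume that $R_{j,\tau_j}$ converges to some $R_\infty$.

For $vh'\in\Omega$, let $m(v)$ be the Levi part of $vh'$. Define $\sigma_\infty(v)\in1+\mathfrak s$ by $\Psi(\sigma_\infty(v))=R_\infty(v)/\Delta(vh')$. We claim that $m(v)\sigma_\infty(v)\in L$.

Apply Lemma 6.1 with $\mathcal A=Q$ and $\cH_s=V\cap A_{Ns}$. Take $S_j=a^{\tau_j}V_1va^{-\tau_j}$, where $V_1=V\cap A_{-Ni}$ and $i$ is so large that $V_1vh'\se\Omega$. Decompose each element of $S_jg_j$ in $W^-Z(1+\mathfrak s)V$, and let $\ell_j$ be the product of the first three components. The first component tends to $1$. So the limit law of $\ell_j$ is the image of Haar measure on $V_1v$ under the continuous map $m\sigma_\infty$. The normalizer hypothesis again follows from (b). This proves the claim.

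In the second case $m=1$, $R_\infty(1)=0$ and $R_\infty\ne0$. Choose $v$ with $R_\infty(v)\ne0$. Then
$$z\mapsto\sigma_\infty\big(\lambda(z^{Nq})v\lambda(z^{-Nq})\big)$$
is a polynomial curve through $1$ in $L\cap W^+$ that does not lie in $V$. This is impossible.

So the first case holds, and $m(v)\in D$. The elements $a^{t_j}wa^{-t_j}$ are bounded modulo $V$, so the $W^+$-component of $vh$ lies in $V$. \ep

\sect{7. Measures that stay away from the cusp}

We keep the notation of Section 6 and assume that $U$ is adapted to $\lambda$. Until Proposition 7.4, we also assume that for some $C$ and all large $t$,
\begin{equation}\tag{7.1}
\mu\{\,x\mid |\Gamma_x\cap A_t|\le C\,\}\ge1/2.
\end{equation}
Take $\mu(\cK)>3/4$, and put $d_0=2J$ and $L^+=L\cap W^+$.

Consider the sets $v(A_t\cap O)x$, with $v$ running over $(L^+\cap A_t)/(L^+\cap O)$. They have equal measure, and they cover no point more than $|\Gamma_x\cap A_t|$ times. Hence
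\begin{equation}\tag{7.2}
\mu\big((A_t\cap O)x\big)\le\frac{|\Gamma_x\cap A_t|}{[L^+\cap A_t:L^+\cap O]}.
\end{equation}

\head{Counting displacements.}
Limits of closed sets are taken in the Chabauty topology.

\head{Lemma 7.1} \emph{There are a sequence $t_j\to\infty$, a graded group $V_0$ with $U_0\le V_0\le W^+$, and a set $\hh\se W^-$ with the following properties.}

\emph{(i) For each $d\ge d_0$, the groups $a^{-t_j}\cV^da^{t_j}$ converge to a group of curves $\cV_0^d$ whose set of values is $V_0$.}

\emph{(ii) Each $h\in\hh$ equals $\lim a^{-t_j}g_ja^{t_j}$ for some displacement sequence.}

\emph{(iii) Every graded subgroup $E\le W^-$ containing $\hh$ has $\chi(E)\ge\chi(V_0)$.}

\emph{(iv) $\hh\se F(V_0,Z)$.}

\pf \emph{Step 1: a stationary limit.} Choose congruence subgroups $O_l\le O$ shrinking to $1$ so slowly that $\cK$ is covered by $p^{o(l)}$ orbits of $O_l$. Let $\cD_l$ be the set of displacements in $O_l$.

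For a closed set $Y\se Q$, let $\beta(Y)$ be the number of right cosets of $O\cap A_1$ that meet $Y\cap O$. For a closed subgroup $Y\le W^+$, let $\alpha(Y)=[Y\cap A_1:Y\cap O]$. These functions are bounded and continuous.

Within one $O_l$-orbit, an orbit of $A_t\cap O$ contains at most $\beta(a^{-t}\cD_la^t)$ orbits of $A_{t+1}\cap O$ that meet $\cK$. So $\cK$ is covered by $p^{o(l)}\prod_{t<l}\beta(a^{-t}\cD_la^t)$ orbits of $A_l\cap O$. By (7.1) and (7.2),
$$\sum_{t<l}\log\beta(a^{-t}\cD_la^t)\ge\sum_{t<l}\log\alpha(a^{-t}L^+a^t)-o(l).$$

Choose $t$ uniformly in $[\sqrt l,l)$ and conjugate the tuple $(\cD_l,L^+,(\cV^d)_d)$ by $a^{-t}$. Let $\mathbb P$ be a limit of the resulting laws as $l\to\infty$. Write $(\hh,L_0^+,(\cV_0^d)_d)$ for the random limit. Then $\mathbb P$ is invariant under conjugation by $a$, and
$$\mathbb E\log\beta(\hh)\ge\mathbb E\log\alpha(L_0^+).$$
Every point in the support of $\mathbb P$ is a limit along some sequence $t_j\to\infty$ for which (ii) holds.

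Each $\cV_0^d$ is invariant under dilations. By Lemma 5.1 it is $q$-closed, with $q$ depending only on $d$. The polynomials of bounded degree vanishing on it define an $a^q$-equivariant Borel map to a Grassmannian. A recurrent point for $a^q$ in a Grassmannian is fixed by $\lambda$. So almost surely $\cV_0^d$ is normalized by $\lambda(b^q)$ for all $b$. Its group of values $V_0^d$ is then a graded subgroup of $L_0^+$.

For $u\in U_0$, the curve $\lambda(z_1)u\lambda(z_1)^{-1}$ is a product of top parts and their inverses. It therefore lies in $\cV_0^d$.

Let $E_N$ be the smallest subgroup of $W^-$ that contains $\hh$ and is normalized by all $\lambda(b^N)$. Averaging over a period and using the invariance of $\mathbb P$, we obtain for all $N$ and $d$
\begin{equation}\tag{7.3}
\mathbb E\chi(E_N)\ge\mathbb E\log\beta(\hh)\ge\mathbb E\log\alpha(L_0^+)\ge\mathbb E\chi(V_0^d).
\end{equation}

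\emph{Step 2: displacements preserve the limit curves.} Let $h=\lim a^{-t_j}g_ja^{t_j}\in\hh$, and let $c=\lim a^{-t_j}c_ja^{t_j}$ with $c_j\in\cV^d$. Choose $s_j$ with $t_j-es_j$ bounded and $a^{-es_j}g_ja^{es_j}\in\GL_n(\oo)$. For a fixed small $b\neq0$, the curve $c_j(b\varpi^{2Js_j}z)$ lies in $\cV[s_j]$.

By Proposition 6.2, its image under $\omega_{g_j}$ is a bounded curve times an element of $\cV$. Undo the dilation and conjugate by $a^{-t_j}$. The bounded factor is contracted to $1$, and we get $\omega_h(c)\in\cV_0^d$. So $\hh$ lies in the subgroup of $W^-$ that preserves $\cV_0^d$. For $d=d_0$, that subgroup contains $E_N$ whenever $N$ is a multiple of a fixed number $q_0$.

\emph{Step 3: an upper bound.} Fix such an $N$, and take $q$ large. Let $\mathfrak e$ and $\mathfrak v$ be the Lie algebras over $k^q$ of $E_N$ and $V_0^{d_0}$. Let $X\in\mathfrak e$ and $u\in U_0$, and put $c(z)=\lambda(z_1)u\lambda(z_1)^{-1}$. Choose $h_\e=1+\e X+o(\e)$ in $E_N$, with $\e\in k^q$ tending to $0$. By Step 2,
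$$\omega_{h_\e}(c)c^{-1}=1+\e Y(z)+o(\e),$$
where $Y$ is a polynomial with values in $\mathfrak v$. Its coefficients therefore lie in $\mathfrak v$.

Modulo terms of degree greater than $d_0$, the series $ch_\e\omega_{h_\e}(c)^{-1}$ takes values in $P^-$. To that order, $Y$ thus agrees with the positive weight part $(\Ad(c)X)^+$. The latter has degree at most $2J=d_0$. Hence $(\Ad(u)X)^+\in\mathfrak v$.

The space
$$\mathfrak m=\{\,X\in\mathfrak q\mid(\Ad(u)X)^+\in\mathfrak v\text{ for all }u\in U_0\,\}$$
is invariant under $U_0$ and $\lambda$. Its negative part contains $\mathfrak e$, and its positive part lies in $\mathfrak v$. By $(*)$,
$$\chi(E_N)\le\chi(V_0^{d_0}).$$

\emph{Step 4: equality.} Combine this with (7.3), noting that $V_0^d$ increases with $d$. Almost surely
$$\chi(E_N)=\chi(V_0^{d_0})=\chi(V_0^d)$$
for all $d\ge d_0$ and all multiples $N$ of $q_0$. Fix one such point in the support of $\mathbb P$. By (a), the group $V_0=V_0^d$ is independent of $d$. This gives (i) and (iii).

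For $c\in\cV_0^{d_0}$ and $h\in\hh$, the $W^+$-component of $c(z)h$ is a rational function of $z$. By Step 2, for every $d$ it agrees up to order $d$ with a polynomial taking values in $V_0$. As $V_0$ is $q$-closed, the rational function takes values in $V_0$ for $z\in(k^q)^2$. Evaluating at $(1,0)$ gives (iv). \ep

\head{From the limit back to the stabilizer.}
Fix $d_1\ge d_0$. Let $\cW$ be the group of curves in $\cV^{d_1}$ that depend only on $z_2$. Its group of values is $V^{d_1}$.

\head{Lemma 7.2} \emph{There are $r\in W^+$ and $q$ such that $r\lambda(b^q)r^{-1}$ normalizes $\cW$ for all $b\in k^*$.}

\pf The normalizer of $\cW$ in $P$ is $q$-closed for some $q$. Let $\mathbf N$ be its Zariski closure, let $\overline{\mathbf N}$ be the image of $\mathbf N$ in $\Res_{k/k^q}Z$, and put $D=\overline{\mathbf N}(k^q)$. We will show that $\hh\se F(V_0,D)$.

This suffices. By Lemma 5.4 and Lemma 7.1(iii), $\lambda$ then takes values in $\overline{\mathbf N}$, where it is central. The kernel of $\mathbf N\to\overline{\mathbf N}$ is unipotent, so a maximal $k^q$-torus of $\mathbf N$ maps isomorphically onto a maximal torus of $\overline{\mathbf N}$. Hence $\lambda$ lifts to $\mathbf N$. Any lift of $\lambda$ to $P$ is conjugate to $\lambda$ under $W^+$.

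Let $h=\lim a^{-t_j}g_ja^{t_j}\in\hh$. Let $c=\lim a^{-t_j}c_ja^{t_j}\in\cV_0^{d_0}$, where all the curves depend only on $z_1$. Let $f$ be a regular function vanishing on $\overline{\mathbf N}$, and let $m_j(\zeta)$ be the Levi part of $c_j(\zeta)g_j$. We claim that there is a $\kappa>0$ such that, for every $d\ge2d_1$,
\begin{equation}\tag{7.4}
|f(m_j(\zeta))|=O(p^{-\kappa t_j})\qquad\text{for }\zeta\in k^q,\ |\zeta|\le p^{-t_j/d}.
\end{equation}
The implied constant may depend on $d$, but $\kappa$ does not.

Choose $s_j$ for this $d$ as in Step 2, and put $l=\lfloor t_j/(8Jd_1)\rfloor$. Fix an integral curve $\gamma\in\cW$, and put $\gamma_j(z_2)=\gamma(\varpi^{-l}z_2)$. The coefficients of $\gamma_j$ of weight $w$ have size at most $p^{wt_j/8}$. Since $d\ge2d_1$, the curve $\gamma_j(z_2)c_j(\zeta z_1)$ lies in $\cV^d[s_j]$ for large $j$. Proposition 6.2 and (6.1) give
$$\gamma_j(z_2)c_j(\zeta z_1)g_j=\eta(z_1,z_2)c'(z_1,z_2),$$
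where $c'\in\cV^d$ and $\eta\to1$ uniformly on $\oo^2$ and in $\zeta$.

Write $\eta(1,0)=n\ell$ with $n\in W^-$ and $\ell\in P$. Then $\ell$ has Levi part $m_j(\zeta)$ and does not depend on $\gamma$ up to the right factor $c'(1,0)$, which we choose to be the one given by the curve $c_j(\zeta z_1)$ alone. The element $n$ is the $W^-$-component of $c_j(\zeta)g_j$, so $\|n-1\|=O(p^{-t_j})$. In particular $\gamma_jn\gamma_j^{-1}\to1$ on $\oo$. Now
$$\gamma_j(z_2)\,n\ell=\eta(1,z_2)\,c'(1,z_2)c'(1,0)^{-1}.$$
So $\ell^{-1}\gamma_j\ell$ is bounded modulo $\cV^d$. By (c), it is bounded modulo $\cW$. Undoing the dilation gives
$$\|\Psi_{\cW}(\ell^{-1}\gamma\ell)\|=O(p^{-l}),$$
where $\Psi_\cW$ is the map of Lemma 5.1 for $\cW$.

Finitely many of the equations $\Psi_\cW(\ell^{-1}\gamma\ell)=0$ define the normalizer of $\cW$. Greenberg's theorem \cite{Gr} says that an integral solution of a fixed polynomial system up to an error $\delta$ lies within $O(\delta^{\kappa'})$ of an exact solution, where $\kappa'>0$ depends only on the system. The system does not depend on $d$, so (7.4) follows.

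The Levi part is unchanged under conjugation by $a$. So $f(m_j(\zeta))$ is a quotient of two polynomials in $\zeta$ of degree at most a fixed $D'$. These converge to the corresponding polynomials for $c(\zeta)h$. By (7.4), the coefficients of the numerator are $O(p^{-\kappa t_j+D't_j/d})$. Taking $d>D'/\kappa$, we see that $f$ vanishes on the Levi part of $c(\zeta)h$. Together with Lemma 7.1(iv), this shows that $h\in F(V_0,D)$. \ep

\head{Proposition 7.3} \emph{There are $r\in W^+$ and $N$ such that $r\lambda(b^N)r^{-1}\in L$ for all $b\in k^*$.}

\pf In Lemma 7.2, enlarge $q$ so that all $\lambda(b^q)$ normalize $V_0$. Pass to a subsequence with $t_j\equiv i\pmod q$. Since $a^{-t_j}ra^{t_j}\to1$, Lemma 7.1(i) gives
$$V^{d_1}=(ra^i)V_0(ra^i)^{-1}.$$
Thus the increasing groups $V^d$, for $d\ge d_0$, are all conjugate to $V_0$. Comparing dimensions, we find that they are all equal.

Translate $\mu$ and $\cK$ by $(ra^i)^{-1}$, and replace $t_j$ by $t_j-i$. Now $V^d=V_0$, and the set $\hh$ is unchanged. For large $s$ the group $A_s$ contains $r$, so the averages over $V_0\cap A_s$ still converge uniformly on $\cK$. These are the only averages used in Proposition 6.4.

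That proposition gives $\hh\se F(V_0,D)$, where $D$ is the closure of the image of $L\cap P$ in $Z$. By Lemma 5.4 and Lemma 7.1(iii), $D$ contains all $\lambda(b^N)$ for some $N$.

Choose an element of $L\cap P$ with Levi part $z=a^Nz_0$, where $z_0\in Z\cap O$. Since $z$ expands $W^+$, this element is conjugate to $z$ under $W^+$. After one more translation we have $z\in L$. If $wm\in L\cap P$ with $w\in W^+$ and $m\in Z$, then $z^{-p^l}wmz^{p^l}\to m$. Hence $D\le L$. \ep

\head{Homogeneity.}
The last step does not use (7.1).

\head{Proposition 7.4} \emph{Suppose that $\lambda(b^N)\in L$ for all $b\in k^*$. Then $L\cap W^-=F(L^+,Z)$, and $\mu$ is homogeneous.}

\pf Replace $\lambda$ by $\lambda^N$, so that $a\in L$. The group $V=L^+$ is graded, contains $U_0$, and equals $V^d$ for large $d$. Put $F=F(V,Z)$ and $B=[F\cap O:F\cap A_1]$. By Lemma 5.4, $B\le p^{\chi(V)}$.

If $h\in L\cap W^-$, then $a^tha^{-t}$ is a displacement sequence for large $t$. So $h\in F$ by Proposition 6.4.

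For the reverse inclusion, let $f$ be a compactly supported function invariant under a congruence subgroup $O'$. Let $\overline f$ be its average over $F\cap O$. Choose $s\ge1$ with $F\cap A_s\le O'$. By Proposition 6.4 there is a congruence subgroup $O''\le O$ such that, for all large $t$, each displacement $g\in O''\cap A_t$ satisfies
\begin{equation}\tag{7.5}
a^{-t}ga^t\in(O'\cap A_s)(F\cap O).
\end{equation}
Shrink $O''$ so that it acts freely at the points of $\cK$ and Corollary 6.3(ii) applies to it.

Call $\xi_t(x)=\cK\cap(O''\cap A_t)x$ an \emph{atom of level $t$}. By (7.5), for large $t$ each atom contains at most $B$ atoms of the next level. Therefore
$$r_t(x)=B^{-t}/\mu(\xi_t(x))$$
is eventually a supermartingale on $\cK$, and it converges almost everywhere. By (7.2), $r_t(x)\ge|\Gamma_{a^{-t}x}\cap O|^{-1}$. Poincar\'e recurrence for $a$ shows that the limit is positive. Hence
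$$\mu(\xi_{t+s}(x))/\mu(\xi_t(x))\to B^{-s}\qquad\text{almost everywhere on }\cK.$$

By (7.5), the atoms of level $t+s$ in $\xi_t(x)$ correspond injectively to the $B^s$ cosets $(F\cap A_s)h$ in $F\cap O$. On the atom corresponding to $h$, the function $f\circ a^{-t}$ equals $f(ha^{-t}x)$. The function $\overline f\circ a^{-t}$ is constant on $\xi_t(x)$. It follows that
$$\int_\cK(f-\overline f)(a^{-t}x)\,d\mu(x)\to0.$$
Since $\mu$ is $a$-invariant and $\mu(\cK)$ can be arbitrarily close to $1$, we get $\int f\,d\mu=\int\overline f\,d\mu$. Thus $F\cap O\le L$. Conjugating by powers of $a$ gives $F\le L$.

Finally, let $\cK'$ be the set of points $x$ for which at least half of $(F\cap O'')x$ lies in $\cK$. It has positive measure. There are $O(B^t)$ atoms of level $t$, and for $x\in\cK'$ the set $(F\cap O'')x$ meets at least a fixed multiple of $B^t$ of them.

So there is an $m$ such that, among any $m$ points of $\cK'$, two have $(F\cap O'')$-orbits meeting a common atom of level $t$ for infinitely many $t$. In the limit, these orbits contain points of $\cK$ that differ by an element of $P\cap O''$. This element lies in $L$ by Corollary 6.3(ii). Thus finitely many $L$-orbits cover $\cK'$. One of them has positive measure, and by ergodicity it has full measure. \ep

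If the finite $p$-subgroups of $\Gamma$ have bounded order, then (7.1) is automatic. In that case Lemma 5.3 and Propositions 7.3 and 7.4, with $Q=\GL_n$, prove the second assertion of Theorem 1.3.

\sect{8. Measures in the cusp}

We now prove Proposition 4.1, which includes the first assertion of Theorem 1.3.

Replacing $k$ and $\cO$ by $k^{1/q}$ and $\mathbb F_p[T^{1/q}]$ gives a situation of the same kind. The group $U$ remains polynomial, by the substitution $z\mapsto z^q$. We allow such extensions, and also translations of $\mu$ accompanied by conjugation of $U$.

Write $\mu$ as the image of a $U$-ergodic measure on $Q/\Gamma'$, where $Q=M\ltimes R$ is block upper triangular and $\Gamma'<Q(\cO)$. Do this with as many blocks as possible. It suffices to treat the new measure, so we call it $\mu$, we write $\Gamma$ for $\Gamma'$, and we let $L$ be its stabilizer in $Q$. Let $\overline\mu$ and $\overline U$ be the projections of $\mu$ and $U$ to $M/\overline\Gamma$ and $M$, where $\overline\Gamma<M(\cO)$ is the image of $\Gamma$.

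\head{Lemma 8.1} \emph{Let $\lambda'$ be a cocharacter of $M$ with determinant $1$ on each block. The images of the measures $\lambda'(\varpi^t)\overline\mu$ in $M/M(\cO)$ form a tight family.}

\pf Fix a block $\GL_m$ and a number $0<l<m$. We claim that for almost every $g\Gamma$, no nonzero decomposable vector in $g\bigwedge^l\cO^m$ is $U$-fixed.

Otherwise, consider the fixed vectors of this kind with norm at most a large constant. They form a finite, $U$-invariant function of $g\Gamma$, which is almost everywhere constant. Choose one such vector $v$. The $\Gamma$-orbit of $g^{-1}v$ is also almost everywhere constant, say $\Gamma w$. Then $\mu$ comes from a measure on $\{g\mid gw=v\}/\operatorname{Stab}_\Gamma(w)$. After conjugation by an element of $M(\cO)$, the stabilizer of $w$ lies in a group with more blocks than $Q$. This proves the claim.

Let $c$ generate $U$, and fix $t$ and a typical $g$. For each nonzero decomposable $w\in\bigwedge^l\cO^m$, the polynomial $\lambda'(\varpi^t)c(z)gw$ is unbounded. Only finitely many of these polynomials have norm less than $1$ at $z=0$. The absolute value of the determinant on each block is almost everywhere constant.

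So nondivergence applies on all large balls, with constants independent of $t$ and $g$. Integrate over $\overline\mu$, and use $U$-invariance, Fatou's lemma and Mahler's criterion. \ep

If $\overline U\ne1$, choose $\lambda'$ for $\overline U$ by Lemma 5.3. If $\overline U=1$, let $\lambda'$ be trivial. The fibers of $Q/Q(\cO)\to M/M(\cO)$ are compact. So by Lemma 8.1, condition (7.1) for $\lambda'$ and its powers holds for $\overline\mu$, and for every measure on $Q/\Gamma$ that projects to $\overline\mu$.

Let $\xi$ be a cocharacter that is scalar on each block and has positive weights on $R$. Put $\lambda=\lambda'+m\xi$ with $m$ large. Then $U\le W^+(\lambda)$, and $P(\lambda)=P(\lambda')R$. The objects $\cV=\cV^d$ and $\cK$, and Corollary 6.3, will refer to $\mu$ and $\lambda$. We may assume $U\ne1$, so $\lambda$ is nontrivial.

\head{Lemma 8.2} \emph{After a translation of $\mu$, the group $L$ contains $\lambda'(b^N)$ for all $b\in k^*$ and some $N$. Also, $L$ contains a compact subgroup $L_2$ such that some orbit of $L_2R$ has positive measure.}

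\pf If $\overline U=1$, then $\overline\mu$ is a point mass and $L_2=1$ works. So assume $\overline U\ne1$. By Proposition 7.3, we may assume that $\overline\mu$ is invariant under all $\lambda'(b^N)$.

\emph{A graded subgroup.} Take a small $O_1$-orbit, for a congruence subgroup $O_1$, that meets $\cK$ in positive measure. The projection of the intersection has positive $\overline\mu$-measure, so it meets its translate by $\lambda'(b^N)$ when $b$ is near $1$. Take such a $b\ne1$. This produces a small displacement in $\lambda'(b^N)R$, and it lies in $L$ by Corollary 6.3(ii).

A suitable $p$-power of this element is diagonalizable, and hence conjugate under $R$ to a power of $\lambda'(b)$. After translating, we may assume that $L$ contains $\lambda'(b')$ for some $b'$ of infinite order. The normalizer of $\cV$ is $q$-closed and contains $\lambda'(b')$. So it contains $\lambda'(b^q)$ for all $b\in k^*$.

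The Zariski closure of $\cV$ is connected and unipotent. It is therefore the product of its subgroups of positive, zero and negative $\lambda'$-weight \cite[2.1.12]{CGP}. Curves in the last two take values in $R$. The values of the first form a $\lambda'$-graded group
$$V^+\le L\cap W^+(\lambda')$$
whose image in $M$ contains $\overline U$.

\emph{Its ergodic components.} Let $V^+$ be any group with these properties, and let $\nu$ be a typical $V^+$-ergodic component of $\mu$, with stabilizer $L_\nu$. Then $\nu$ projects to $\overline\mu$.

The group $V^+$ is generated by the curves $\lambda'(z^q)v\lambda'(z^{-q})$. Its image in $M$ is graded and contains $\overline U$, so it contains $\overline U_0$. Thus $V^+$ is adapted to a power of $\lambda'$. By Propositions 7.3 and 7.4, $\nu$ is homogeneous, and $L_\nu$ contains all $r\lambda'(b^N)r^{-1}$ for some $r\in W^+(\lambda')$ and some $N$. In particular, $V_\nu=L_\nu\cap W^+(\lambda')$ is generated by polynomial curves.

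Choose $\cK$ with $\nu(\cK)>0$. Elements of $L_\nu\cap P(\lambda)$ near $1$ are displacements. So they lie in $L$ and normalize $\cV$. Since the normalizer of $\cV$ is $q$-closed, it contains $V_\nu$ and, after enlarging $N$, all $r\lambda'(b^N)r^{-1}$. Almost every point for $\nu$ is generic for $\mu$. By Corollary 6.3(i), these elements all lie in $L$.

\emph{Conclusion.} Translate $\mu$ by $r^{-1}$. This gives the first assertion. Now repeat the last step with the graded group $V^+=L\cap W^+(\lambda')$.

For almost every component $\nu$ we get $V_\nu=V^+$. We also have
$$r\lambda'(b^N)r^{-1}\lambda'(b^{-N})\in L\cap W^+(\lambda')=V^+,$$
with $r$ and $N$ depending on $\nu$. So $\lambda'(b^N)\in L_\nu$. By Proposition 7.4,
$$L_\nu\cap W^-(\lambda')=F(V^+,Z(\lambda')).$$
The right side does not depend on $\nu$, so it preserves $\mu$. By Lemma 5.2, $L$ now contains a compact open subgroup $L_2$ of $L_\nu$. An $L_2$-orbit has positive $\nu$-measure, and $\nu$ projects to $\overline\mu$. Hence an $L_2R$-orbit has positive $\mu$-measure. \ep

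\head{Proof of Proposition 4.1.}
Let $Y$ be an $L_2R$-orbit of positive measure. Let $\cK'$ be the set of $x\in Y$ such that $\ell x\in\cK$ for more than half of the $\ell\in L_2$. If $\cK$ is large, then $\cK'$ has positive measure. Choose a compact open subgroup $R_1\le R$, normalized by $L_2$, to which Corollary 6.3(ii) applies. Some $L_2R_1$-orbit meets $\cK'$ in positive measure.

Suppose that $x$ and $ux$ lie in $\cK'$, with $u\in R_1$. For some $\ell\in L_2$, both $\ell x$ and $\ell ux$ lie in $\cK$. Thus $\ell u\ell^{-1}$ is a displacement, and $u\in L$. So an $L$-orbit has positive measure, and $\mu$ is homogeneous.

It remains to prove the assertion about conjugates of $U$. Put $L^-=L\cap W^-(\lambda')$, and let $N_\cV$ be the normalizer of $\cV$ in $P(\lambda')$. Choose $q$ so that both groups are $q$-closed. The group $L\cap P(\lambda')$ lies in $P(\lambda)$, so it normalizes $\cV$. By Lemmas 5.2 and 8.2, there is a compact open subgroup $L_0\le L$ with
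$$L_0\se L^-N_\cV.$$
If $\lambda'$ is trivial this is clear, since then $P(\lambda')=Q$. Shrink $L_0$ so that its Zariski closure over $k^q$ is connected.

The group $L_0$ contains $c(z)$ for all small $z$, where $c$ generates $U$. So its $q$-closure contains $U$, and is also the $q$-closure of the open subgroup $L_1=\langle L_0,U\rangle$.

Let $g$ lie in this $q$-closure. By Zariski density, $\ell g\in W^-(\lambda')P(\lambda')$ for some $\ell\in L_0$. The set $L^-N_\cV$ is relatively $q$-closed in $W^-(\lambda')P(\lambda')$, so it contains $\ell g$. Thus $g\in LN_\cV$. Since $N_\cV$ normalizes $V^d$, and $U\le V^d\le L$, we conclude that $gUg^{-1}\le L$. \ep

\end{document}
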